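\documentclass[twoside,a4paper,reqno,11pt]{amsart}
\usepackage[top=28mm,right=28mm,bottom=28mm,left=28mm]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb,hyperref}

\newcommand{\bC}{{\mathbf C}}
\newcommand{\bO}{{\mathbf O}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\fpr}{\operatorname{fpr}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}

\theoremstyle{definition}
\newtheorem*{deff}{Definition}
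\newtheorem{remk}{Remark}

\begin{document}

\title[Fixed point ratios without the classification]{Fixed point ratios and commuting $p$-elements \\ without the classification}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a finite primitive permutation group and let $x \in G$ have prime order $p$. We prove, without the classification of finite simple groups, that the proportion of points fixed by $x$ is at most $p^{-c}$ for an absolute constant $c>0$, unless $G$ is a Cameron group. A bound of this kind, due to Burness and Guralnick, is the means by which the classification enters the theorem of Burness, Guralnick, Moret\'o and Navarro on the commuting probability of $p$-elements. Our method also removes the classification from that theorem, extends it to normal subsets closed under products of commuting elements, and answers two questions of Mart\'inez.
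\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $G$ be a finite group and let $p$ be a prime. Burness, Guralnick, Moret\'o and Navarro \cite{BGMN} have shown that a $p$-element outside $\bO_p(G)$ commutes with at most $1/p$ of the $p$-elements of $G$. From this they obtain a local form of Gustafson's $5/8$ theorem \cite{Gus}: if two random $p$-elements commute with probability greater than
\[
f(p) = \frac{p^2+p-1}{p^3},
\]
then $G$ has a normal abelian Sylow $p$-subgroup. Mart\'inez \cite{Ma} has extended both results to sets of primes.

The statements are elementary, but the proofs need the classification of finite simple groups, which enters through a theorem of Burness and Guralnick \cite{BG} on fixed point ratios. Estimates for fixed point ratios also underlie much of what is known about bases, generation and monodromy groups (see the survey \cite{Bur}). One would therefore like a reason for these ratios to be small that does not involve examining the simple groups one family at a time. The purpose of this paper is to give one.

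\begin{deff}
Let $G$ act on a finite set $\Omega$. If $H$ is an element or a subgroup of $G$, then $\Fix(H)$ is its set of fixed points and
\[
\fpr(H) = \fpr(H,\Omega) = |\Fix(H)|/|\Omega|
\]
is its \emph{fixed point ratio}. A primitive group $G$ is a \emph{Cameron group} if $(A_m)^r \leqs G \leqs S_m \wr S_r$ with $m \geqs 5$ and $r \geqs 1$, acting on $r$-tuples of $\ell$-element subsets of $\{1,\ldots,m\}$ for some $1 \leqs \ell<m/2$.
\end{deff}

No proof in this paper depends on the classification. Our main result is as follows.

\begin{thmA}
There is an absolute constant $c>0$ with the following property. If $G$ is a finite primitive permutation group and $x \in G$ has prime order $p$, then either
\[
\fpr(x) \leqs p^{-c},
\]
or $G$ is a Cameron group.
\end{thmA}

For example, if $p$ is large enough, then a doubly transitive group of degree $n$ containing an element of order $p$ with $n/100$ fixed points is $A_n$ or $S_n$, however large $n$ may be. As far as we know, no bound tending to $0$ with $p$ has been proved before without the classification, even for doubly transitive groups. The line of work running from Jordan and Manning to Praeger \cite{Pr} treats elements with fewer than $p$ cycles of length $p$. The bounds of Bochert and Babai on the minimal degree (see \cite[Chapter 5]{DM}) take no account of the order of the element. For earlier progress in removing the classification from the theory of primitive groups, see \cite{Ba1,Ba2,SW}.

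\begin{remk}
With the classification, the bound in Theorem A holds with $1/\sqrt{p+1}$ in place of $p^{-c}$, by \cite[Corollary 2]{BG}; see also \cite{GM,LS}. So the advance lies in dispensing with the classification, and we do not recover the exponent: our $c$ is very small. The bound has the correct form, since a transvection in ${\rm PSL}_d(p)$ fixes about $1/p$ of the points of projective space.
\end{remk}

One step in the proof is a bound on character values. With the classification, this follows from work of Gluck \cite{Gl} on groups of Lie type.

\begin{thmB}
There is an absolute constant $\lambda>0$ such that if $T$ is a nonabelian finite simple group that is not an alternating group, then
\[
|\chi(t)| \leqs (1-\lambda)\chi(1)
\]
for every nontrivial irreducible character $\chi$ of $T$ and every $1 \ne t \in T$.
\end{thmB}

For commuting probabilities the method gives sharp bounds, and the next two results are new even if the classification is allowed. Call a nonempty normal subset $X$ of $G$ \emph{closed} if $xy \in X$ whenever $x,y \in X$ commute. Examples are the set $G_\pi$ of $\pi$-elements, for any set of primes $\pi$, and the set of solutions of $x^n=1$, for any $n$. We write $\bC_X(x) = X \cap \bC_G(x)$, and $\Pr(X)$ denotes the probability that two random elements of $X$ commute.

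\begin{thmC}
Let $X$ be a closed subset of a finite group $G$ and let $x \in X$. If $p$ is any prime such that the $p$-part of $x$ is not in $\bO_p(G)$, then
\[
\frac{|\bC_X(x)|}{|X|} \leqs \frac{1}{p}.
\]
\end{thmC}

\begin{thmD}
Let $X \ne \{1\}$ be a closed subset of a finite group $G$ that meets the Fitting subgroup $\bF(G)$ trivially. If $p$ is the smallest prime dividing the order of an element of $X$, then $\Pr(X) \leqs f(p)$.
\end{thmD}

Taking $X=G_\pi$ gives \cite[Theorems A and C]{BGMN} and the main results of \cite{Ma}. It also settles the two questions raised after Theorem B in \cite{Ma}; see Corollary \ref{c:pi}.

\begin{remk}
Both bounds are attained by the $p$-elements of ${\rm PSL}_2(p)$. Some hypothesis on $\bF(G)$ is needed in Theorem D. Indeed, if $X$ is the set of solutions of $x^2=1$ in $(C_2)^k \wr C_2$, then $\Pr(X)<1$ but $\Pr(X) \to 1$ as $k \to \infty$.
\end{remk}

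The proofs of Theorems A, C and D start from Wielandt's zipper lemma, which produces subgroups fixing at most one point in a primitive action. A single application gives Theorem C. Repeated application shows that only alternating sections can account for a large set of fixed points (Proposition \ref{p:descent}). This does not yet prove Theorem A, because groups such as ${\rm GL}_d(2)$ have large alternating sections. The main work is to show that, for a suitably extremal element, an alternating quotient of an overgroup forces the set of fixed points to be almost invariant under that overgroup. This is then contradicted using Theorem B.

We borrow several ideas. The commutator estimates in Section \ref{s:thmb} are modelled on those of Bochert for permutation groups and of Frobenius and Bieberbach for linear groups. The splitting argument in Lemma \ref{l:points} adapts the construction of good sets in stable graphs by Malliaris and Shelah \cite{MS}. The mixing estimate in Proposition \ref{p:main} is the standard one for quasirandom groups \cite{Go}.

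\section{Some preliminary results}\label{s:prel}

All groups and sets are finite, and groups act on the right. The constants implied by $O(\cdot)$ are absolute. We begin by collecting the results we quote, all of which were proved without the classification.

\begin{thm}\label{t:quoted}
\leavevmode
\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[{\rm (i)}] {\rm (Wielandt \cite[Theorem 2.9]{Is})} Suppose $H \leqs L$ is subnormal in every proper subgroup of $L$ containing it, but is not subnormal in $L$. Then $H$ lies in a unique maximal subgroup of $L$.
\item[{\rm (ii)}] {\rm (Jordan \cite[Section 3.3]{DM})} If a primitive group of degree $n$ does not contain $A_n$ and has a nontrivial element moving at most $s$ points, then $n$ is bounded in terms of $s$.
\item[{\rm (iii)}] {\rm (Babai \cite{Ba1,Ba2})} If a primitive group $L$ of degree $n$ does not contain $A_n$, then $\log|L| = O(n^{1/2}\log^2 n)$.
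\item[{\rm (iv)}] {\rm (Feit and Thompson \cite{FT})} A group with a faithful complex representation of degree less than $(p-1)/2$ has a normal Sylow $p$-subgroup.
\item[{\rm (v)}] {\rm (Scott \cite{Sc})} A subdirect product of nonabelian simple groups $T_1,\ldots,T_r$ is a direct product of full diagonal subgroups, one for each part of a partition of $\{1,\ldots,r\}$.
\item[{\rm (vi)}] {\rm (Ingham \cite{In})} For all large $n$ there is a prime in $[n,n+n^{0.65}]$.
\end{itemize}
\end{thm}

The \emph{subnormal closure} of $D$ in $Y$ is the smallest subnormal subgroup $L$ of $Y$ containing $D$. It satisfies $L = \la D^L \ra$. We will also use the fact that fixed point ratios do not decrease on passing to a system of blocks.

\begin{lem}\label{l:frattini}
Let $\phi: H \to Q$ be a surjective homomorphism and let $x \in H$ be a $p$-element. Then $x$ lies in a subgroup $H_0$ such that $\phi(H_0)=Q$ and $H_0 \cap \ker\phi$ is solvable.
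\end{lem}

\begin{proof}
Choose $H_0$ minimal subject to $x \in H_0$ and $\phi(H_0)=Q$, and set $N = H_0 \cap \ker\phi$. Then $x$ normalizes a Sylow $p$-subgroup $P$ of $N$, and the Frattini argument and minimality give $P \trianglelefteq H_0$. Since $N/P$ is a $p'$-group, $x$ normalizes a Sylow $q$-subgroup of $N/P$ for each prime $q$. These are normal for the same reason, so $N/P$ is nilpotent.
\end{proof}

\begin{lem}\label{l:residual}
Let $\phi$ be a homomorphism from $H$ onto a nonabelian simple group $T$. Then there is a unique smallest normal subgroup $B_\phi(H)$ of $H$ with image $T$. If $V$ is subnormal in $H$ and $\phi(V)=T$, then $B_\phi(H) = B_\phi(V) \leqs V$.
\end{lem}

\begin{proof}
If two normal subgroups have image $T$, then so does their commutator, and hence their intersection. This proves the first claim. For the second we may assume by induction that $V \trianglelefteq H$. Then $B_\phi(H) \leqs V$, so $B_\phi(V) \leqs B_\phi(H)$. The uniqueness of $B_\phi(V)$ implies that it is normal in $H$, which gives the reverse inclusion.
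\end{proof}

Now let $\phi: H \to A_m$ be surjective. For a subset $S$ of $\{1,\ldots,m\}$ with $|S| \geqs 5$, define
\[
H_S = \phi^{-1}(\Alt(S)), \qquad U_S = B_\phi(H_S).
\]
Note that $U_S$ contains an element of order $q$ for each prime $q \leqs |S|$.

\begin{lem}\label{l:atoms}
With this notation, the following hold for subsets $R,S$ of size at least $5$.
\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[{\rm (i)}] $U_S^h = U_{S\phi(h)}$ for all $h \in H$, and $U_R \leqs U_S$ if $R \subseteq S$.
\item[{\rm (ii)}] If $R \cap S \ne \emptyset$, then $U_{R \cup S} = \la U_R,U_S \ra$.
\item[{\rm (iii)}] Suppose $x \in H$ has prime order $p \geqs 5$ and $S$ is the support of a $p$-cycle of $\phi(x)$. Then the subnormal closure of $\la x \ra$ in $H_S\la x \ra$ contains $U_S$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) follows from uniqueness and the fact that $U_S \cap H_R$ is a normal subgroup of $H_R$ with image $\Alt(R)$. In (ii), the group $\la U_R,U_S \ra$ has image $\Alt(R \cup S)$ and is normalized by $\ker\phi$. So it is normal in $H_{R \cup S}$ and contains $U_{R \cup S}$.

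For (iii), let $L$ be the subnormal closure. The image of $H_S\la x \ra$ is $\Alt(S) \times Z$ with $|Z| \leqs p$. The projection of $\phi(L)$ to $\Alt(S)$ is nontrivial and subnormal, so it is all of $\Alt(S)$. Thus $[L,L]$ is a subnormal subgroup of $H_S$ with image $\Alt(S)$, and Lemma \ref{l:residual} applies.
\end{proof}

\section{Proofs of Theorems C and D}\label{s:thmcd}

\begin{proof}[Proof of Theorem C]
A closed set contains all powers of its elements. We may therefore replace $x$ by its $p$-part, in which case $\la x \ra$ is not subnormal in $G$. Let $L$ be minimal among the subgroups that contain $x$ and in which $\la x \ra$ is not subnormal. By Theorem \ref{t:quoted}(i), $x$ lies in a unique maximal subgroup $M$ of $L$. Since $\la x \ra$ is subnormal in $M$, the subgroup $M$ is not normal in $L$, so it is self-normalizing.

Let $M_1,\ldots,M_n$ be the $L$-conjugates of $M$, and choose corresponding conjugates $x_i \in M_i$ of $x$. As $x$ normalizes exactly one $M_i$, we have $n \geqs p+1$. Moreover, $M_i$ is the only maximal subgroup of $L$ containing $x_i$, so
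\[
\la x_i,x_j \ra = L \quad \mbox{for all } i \ne j.
\]
Set $Y = X \cap \bC_G(L)$. The sets $\bC_X(x_i) \setminus Y$ are pairwise disjoint, whence
\begin{equation}\label{e:c1}
n|\bC_X(x)| \leqs |X|+(n-1)|Y|.
\end{equation}

Next, the elements $1$ and $x_i^a$, for $1 \leqs i \leqs n$ and $1 \leqs a<p$, lie in distinct cosets of $\bC_G(L)$. For otherwise some $x_i$ would be central in $L$, or two different $x_i$ would commute and $L$ would be abelian. In either case $\la x \ra$ would be normal in $L$. Since $X$ is closed, it contains the sets $Y$ and $Yx_i^a$, so
\begin{equation}\label{e:c2}
|X| \geqs (1+n(p-1))|Y|.
\end{equation}
Combining \eqref{e:c1} and \eqref{e:c2}, we get
\[
\frac{|\bC_X(x)|}{|X|} \leqs \frac{1}{n}\left(1+\frac{n-1}{1+n(p-1)}\right) = \frac{p}{1+n(p-1)} \leqs \frac{1}{p}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem D]
If $1 \ne x \in X$ and $q$ is a prime dividing $o(x)$, then the $q$-part of $x$ is a nontrivial element of $X$, so it is not in $\bO_q(G)$. Hence $|\bC_X(x)| \leqs |X|/p$ by Theorem C, and \eqref{e:c2} shows that $|X| \geqs p^2$. As in \cite{BGMN}, it follows that
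\[
\Pr(X) \leqs \frac{1}{p}+\frac{1}{|X|}\left(1-\frac{1}{p}\right) \leqs f(p). \qedhere
\]
\end{proof}

Parts (i) and (ii) of the next result answer the questions of Mart\'inez, who proved (ii) when the generalized Fitting subgroup is a $\pi'$-group. Part (iii) was proved in \cite{BGMN,Ma} using the classification.

\begin{cor}\label{c:pi}
Let $\pi$ be a nonempty set of primes and let $x \in G_\pi \setminus \bO_\pi(G)$ in {\rm (i)} and {\rm (ii)}.
\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[{\rm (i)}] We have $|\bC_G(x)_\pi|/|G_\pi| \leqs 1/q$, where $q$ is the smallest prime dividing $o(x)$.
\item[{\rm (ii)}] If $\bO_\pi(G)=1$, then the same bound holds with $q$ the largest prime dividing $o(x)$.
\item[{\rm (iii)}] If $p = \min\pi$ and $\Pr(G_\pi)>f(p)$, then $G$ has a normal abelian Hall $\pi$-subgroup.
\end{itemize}
\end{cor}

\begin{proof}
Parts (i) and (ii) are immediate from Theorem C. In (iii), put $N = \bO_\pi(G)$. Then $G_\pi$ is the full preimage of $(G/N)_\pi$, so $\Pr((G/N)_\pi)>f(p)$. Since $f$ is decreasing, Theorem D implies that $G/N$ is a $\pi'$-group. Thus $\Pr(N)>f(p)$, and $N$ is abelian by the elementary \cite[Lemma 4.2]{BGMN}.
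\end{proof}

\section{Proof of Theorem B}\label{s:thmb}

Let $T$ be a nonabelian simple group and set
\[
\gamma = \min\{1-\re\chi(t)/\chi(1) \,:\, 1_T \ne \chi \in {\rm Irr}(T),\ 1 \ne t \in T\} > 0.
\]
Fix $\chi$ and $x \in T$ attaining the minimum, and let $C$ be the conjugacy class of $x$. For $z \in C$, let $\Gamma(z)$ be the set of elements of $C$ that do not commute with $z$, and write $|\Gamma(z)| = \nu|C|$. In the next two lemmas we assume that $\gamma \leqs 2^{-8}$.

\begin{lem}\label{l:rank}
We have $0<\nu \leqs 8\gamma$, and $T$ has a nontrivial irreducible unitary representation in which $x-1$ has rank at most $2^{13}$.
\end{lem}

\begin{proof}
Identify $T$ with its image in a unitary representation affording $\chi$. Let $\tau$ be the normalized trace and put $\|a\|_2^2 = \tau(a^*a)$. Then $\|t-1\|_2^2 \geqs 2\gamma$ for all $1 \ne t \in T$, with equality on $C$. For $y,z \in C$ set
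\[
a_y = 2-y-y^{-1}, \qquad k(y,z) = \tau(a_ya_z) = \|(y-1)(z-1)\|_2^2.
\]
Here $0 \leqs a_y \leqs 4$ and $\tau(a_y)=2\gamma$, so $k(y,y) \leqs 8\gamma$. By Schur's lemma, the average of $a_z$ over $z \in C$ is the scalar $2\gamma$, so $\EE_z\, k(y,z) = 4\gamma^2$.

If $y$ and $z$ do not commute, then
\[
2\gamma \leqs \|yz-zy\|_2^2 = \|(y-1)(z-1)-(z-1)(y-1)\|_2^2 \leqs 4k(y,z).
\]
Averaging over $z$ gives $\nu \leqs 8\gamma$. In the other direction, decomposing the permutation character of $T$ on $C$ gives $(1-\nu)|C| \leqs 1+(1-\gamma)(|C|-1)$, so $\nu \geqs \gamma/2$.

Give $C$ the uniform probability measure and let $\mathcal K$ be the operator on $L^2(C)$ with kernel $k$. Since $k$ is a Gram kernel, $\mathcal K$ is positive semidefinite. It commutes with $T$ and satisfies
\[
\tr \mathcal K \leqs 8\gamma, \qquad \tr \mathcal K^2 = \EE\, k(y,z)^2 \geqs \nu\gamma^2/4 \geqs \gamma^3/8.
\]
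The constant functions have eigenvalue $4\gamma^2$. So if $\theta$ is the largest eigenvalue on their orthogonal complement, then $8\gamma\theta \geqs \gamma^3/8-16\gamma^4 \geqs \gamma^3/16$. The corresponding eigenspace has dimension at most $8\gamma/\theta \leqs 2^{10}/\gamma$. It therefore contains a nontrivial irreducible submodule $W$ of dimension $d \leqs 2^{10}/\gamma$.

For $y \in C$, let $w_y$ be the unit vector in the direction of the projection to $W$ of the indicator function of $y$. These vectors are permuted transitively by $T$. Let $\Pi$ be the orthogonal projection of $W$ onto the image of $x-1$. If $y$ commutes with $x$, then $x$ fixes $w_y$ and $\Pi w_y=0$. Schur's lemma now gives
\[
\operatorname{rank}(\Pi)/d = \EE_y \|\Pi w_y\|^2 \leqs \nu,
\]
and thus $\operatorname{rank}(\Pi) \leqs \nu d \leqs 2^{13}$.
\end{proof}

\begin{lem}\label{l:points}
The group $T$ has a nontrivial transitive action in which $x$ moves $O(1)$ points.
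\end{lem}

\begin{proof}
We work in the representation given by Lemma \ref{l:rank}, with the unnormalized norm $\|a\|^2 = \tr(a^*a)$. Choose $1 \ne g \in T$ with $\|g-1\|$ minimal, and a conjugate $h$ of $g$ that does not commute with $g$. Then $\|g-1\| \leqs \|gh-hg\| \leqs 2\|g-1\|^2$. Hence $\|t-1\| \geqs 1/2$ for all $1 \ne t \in T$.

Let $y,z \in C$ and put $Y=y-1$ and $Z=z-1$, so that $\|Y\|^2 = \|Z\|^2 \leqs 2^{15}$. Then
\[
\|yz-zy\|^2 = 2\tr(Y^*YZ^*Z)-2\re\tr(Z^*Y^*ZY).
\]
The first trace is the pairing of the matrices $Y^*Y$ and $Z^*Z$. The second is the pairing of the arrays $(Y^*_{jk}Y_{li})$ and $(Z^*_{ij}Z_{kl})$, indexed by $(i,j,k,l)$. All four have norm at most $2^{15}$. So there are vectors $\Phi_z,\Psi_y$ in a real Euclidean space, of norm at most an absolute constant $b$, with $\la \Phi_z,\Psi_y \ra = 4\|yz-zy\|^2$. In particular,
\begin{equation}\label{e:margin}
\la \Phi_z,\Psi_y \ra \geqs 1 \ \mbox{ if } y \in \Gamma(z), \qquad \la \Phi_z,\Psi_y \ra = 0 \ \mbox{ otherwise.}
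\end{equation}

For a nonempty set $Q \subseteq C$, let $v(Q) \in [0,b^2]$ be the maximum of $\EE\|\Psi_y-\EE\Psi_y\|^2$ over all probability measures on $Q$. Suppose $Q_1 = Q \cap \Gamma(z)$ and $Q_0 = Q \setminus \Gamma(z)$ are both nonempty. By \eqref{e:margin}, the means of $\Psi_y$ under measures on $Q_0$ and on $Q_1$ are at distance at least $1/b$. Averaging the two optimal measures, we obtain
\begin{equation}\label{e:var}
v(Q) \geqs \min\{v(Q_0),v(Q_1)\}+\frac{1}{4b^2}.
\end{equation}

Start with $Q = \Gamma(x)$, and at each stage write $|Q| = \alpha|\Gamma(x)|$. If some $z \in C$ splits $Q$ into parts $Q_0,Q_1$ that both have size at least $\alpha|Q|/20$, replace $Q$ by the part with the smaller value of $v$. The new value of $\alpha$ is at least $\alpha^2/20$, and by \eqref{e:var} this can happen at most $4b^4$ times. We end with a set $Q \subseteq \Gamma(x)$ for which $1/\alpha = O(1)$, together with a set $P \subseteq C$ such that
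\[
|Q \setminus \Gamma(z)|<\alpha|Q|/20 \ \mbox{ for } z \in P, \qquad |Q \cap \Gamma(z)|<\alpha|Q|/20 \ \mbox{ for } z \in C \setminus P.
\]
Clearly $x \in P$. Counting noncommuting pairs in $P \times Q$ gives $|P| \leqs 2\nu|C|<|C|$. Therefore $T$ acts transitively and nontrivially on $\Delta = \{P^g : g \in T\}$.

If $z \in P^g \setminus P^h$, then $Q^g \cap Q^h$ is covered by $Q^g \setminus \Gamma(z)$ and $Q^h \cap \Gamma(z)$. Hence
\begin{equation}\label{e:sep}
|Q^g \cap Q^h|<\alpha|Q|/10 \quad \mbox{whenever } P^g \ne P^h.
\end{equation}
If $x \notin P^g$, then $x$ commutes with at least $19/20$ of the elements of $Q^g$, so $P^{gx}=P^g$ by \eqref{e:sep}. It remains to bound the number $s$ of members of $\Delta$ that contain $x$. They give $s$ subsets $Q^g \cap \Gamma(x)$ of $\Gamma(x)$, each of density at least $19\alpha/20$, whose pairwise intersections have density less than $\alpha^2/10$. If $u \geqs 19s\alpha/20$ is the sum of their densities, then the Cauchy--Schwarz inequality yields
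\[
u^2 \leqs u+s^2\alpha^2/10 \leqs u+u^2/9.
\]
Thus $u \leqs 9/8$ and $s \leqs 2/\alpha = O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose $T$ is not an alternating group. If $\gamma \leqs 2^{-8}$, pass from the action in Lemma \ref{l:points} to a primitive action on blocks. This is faithful and $x$ still moves $O(1)$ points, so $|T| = O(1)$ by Theorem \ref{t:quoted}(ii). It follows that $\gamma \geqs \gamma_0$ in all cases, for an absolute constant $\gamma_0>0$.

Now let $\psi$ be any nontrivial irreducible character of $T$ and let $1 \ne t \in T$. Since $\psi\bar\psi$ contains $1_T$ exactly once and $\psi(1) \geqs 2$, we have
\[
|\psi(t)|^2 \leqs 1+(1-\gamma_0)(\psi(1)^2-1) \leqs (1-3\gamma_0/4)\psi(1)^2. \qedhere
\]
\end{proof}

\section{Proof of Theorem A}\label{s:thma}

We start with a result on arbitrary actions. It says that, in the absence of large alternating sections, a subgroup generated by $p$-elements has hardly more fixed points than its subnormal closure.

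\begin{prop}\label{p:descent}
Let $p \geqs 5$ be a prime and let $m_0 \geqs p$. Let $L$ act on a set $\Omega$ and suppose $L = \la D^L \ra$, where $D$ is a subgroup generated by $p$-elements. Assume there is no surjection $\phi: H \to A_m$ with $D \leqs H \leqs L$, $\phi(D) \ne 1$ and $m>m_0$. Then
\[
\fpr(D) \leqs \fpr(L)+\frac{m_0-p}{p}+O(p^{-2/5}).
\]
\end{prop}

\begin{proof}
It suffices to bound the fixed point ratio of $D$ on each nontrivial orbit of $L$. Passing to maximal blocks in such an orbit, we obtain a primitive group $L_1$ of degree $n_1>1$. It is the normal closure of the image $D_1$ of $D$, so $D_1 \ne 1$ and $n_1 \geqs p$.

Suppose $D_1$ has a fixed point. Then $D_1<L_1$ and $L_1$ is not regular, so distinct points have distinct stabilizers. Choose $H_1$ maximal among the proper subgroups of $L_1$ with $D_1 \leqs H_1 = \la D_1^{H_1} \ra$. If $H_1 \leqs Y<L_1$, then the subnormal closure of $H_1$ in $Y$ has the same property, so it equals $H_1$. On the other hand, $H_1$ is not subnormal in $L_1$, since its normal closure is $L_1$. By Theorem \ref{t:quoted}(i), $H_1$ lies in a unique maximal subgroup, so it fixes at most one point.

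Choose a nontrivial orbit of $H_1$ on which the fixed point ratio of $D_1$ is largest, and pass to maximal blocks. This gives a primitive group $L_2$, which is the normal closure of the image $D_2$ of $D_1$, with
\[
\fpr(D_1) \leqs 1/n_1+\fpr(D_2), \qquad |L_2| \leqs |L_1|/2.
\]
We continue until some $D_i$ has no fixed points. In this way we get $\fpr(D_1) \leqs \sum_i 1/n_i$, where $n_i \geqs p$ is the degree of $L_i$ and $|L_{i+1}| \leqs |L_i|/2$. Each $L_i$ is a quotient of a subgroup of $L$ containing $D$, in which $D$ has nontrivial image.

If $L_i$ contains $A_{n_i}$, then $L_i = A_{n_i}$, as it is generated by elements of odd order. Thus $n_i \leqs m_0$. Each degree arises in this way at most once, so these terms contribute at most $(m_0-p+1)/p$. For the remaining terms, the positive integers $t_i = \lfloor \log_2|L_i| \rfloor$ are distinct, and $t_i = O(n_i^{3/5})$ by Theorem \ref{t:quoted}(iii). Their contribution is therefore at most
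\[
\sum_{t \geqs 1}\min\{1/p,\,O(t^{-5/3})\} = O(p^{-2/5}). \qedhere
\]
\end{proof}

We now fix some constants. Let $\lambda<1$ be as in Theorem B and put $\kappa = \lambda^2/64$. Choose an integer $k \geqs 2$ with $k(1-\kappa)^{k-1}<1/2$, and set
\[
c_0 = \min\left\{\frac{1}{15},\,\frac{2}{5k},\,\frac{\kappa}{8}\right\}.
\]
Finally, let $K$ be a constant that is sufficiently large in terms of these. The constants implied by $O(\cdot)$ below do not depend on $K$.

Let $G$ act on $\Omega$ and let $\mu$ be the uniform probability measure on $\Omega$. Say that $x \in G$ is \emph{extremal} if it has prime order and it maximizes
\[
\fpr(x)-K\,o(x)^{-c_0}
\]
among the elements of prime order in $G$, and this maximum is positive. In the next two lemmas, $x$ is extremal of order $p$, and we write $F = \Fix(x)$ and $\delta = \mu(F)$. Thus $\delta>Kp^{-c_0}$, so $p>K$ is large. If the order of a subgroup $V \leqs G$ is divisible by a prime $q$, then
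\begin{equation}\label{e:ext}
\fpr(V) \leqs \delta+K(q^{-c_0}-p^{-c_0}).
\end{equation}

The first lemma shows that an extremal element cannot be visible in two alternating quotients of different sizes. If it were, we could increase the prime while losing almost no fixed points.

\begin{lem}\label{l:two}
Suppose $x \in H \leqs G$, and let $\phi_1: H \to A_p$ and $\phi_2: H \to A_m$ be surjections with $\phi_1(x) \ne 1$ and $\phi_2(x) \ne 1$. Then $m<p+2p^{2/3}$.
\end{lem}

\begin{proof}
Suppose not. Then $(\phi_1,\phi_2)$ maps $H$ onto $A_p \times A_m$, and by Lemma \ref{l:frattini} we may assume that its kernel is solvable. Define the subgroups $H_S$ and $U_S$ using $\phi_2$, and put $B = B_{\phi_1}(H)$. Let $S$ be the support of a $p$-cycle of $\phi_2(x)$, let $Y = H_S\la x \ra$, and let $L$ be the subnormal closure of $\la x \ra$ in $Y$.

The nonabelian composition factors of $Y$ are two copies of $A_p$, so $Y$ has no alternating section of larger degree. Proposition \ref{p:descent} with $m_0=p$ gives
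\[
\fpr(L) \geqs \delta-\varepsilon, \quad \mbox{where } \varepsilon = O(p^{-2/5}).
\]
By Lemma \ref{l:atoms}(iii) we have $U_S \leqs L$. The group $N = \ker\phi_2$ is normal in both $H$ and $Y$, and $\phi_1(N)=A_p$. Also $\phi_1(L)=A_p$, since it is a nontrivial subnormal subgroup. So Lemma \ref{l:residual} yields
\[
B = B_{\phi_1}(N) = B_{\phi_1}(Y) \leqs L.
\]

The set $E = \Fix(B)$ is $H$-invariant, and $\mu(E) \leqs \delta$ by \eqref{e:ext}. Since $\Fix(L) \subseteq E \cap \Fix(U_S)$, it follows that
\[
\mu(E) \geqs \delta-\varepsilon, \qquad \mu(E \setminus \Fix(U_S)) \leqs \varepsilon.
\]
Conjugating by $H$, we see that the second inequality holds for every subset $S$ of size $p$.

By Theorem \ref{t:quoted}(vi) there is a prime $q$ with $p+p^{2/3} \leqs q \leqs p+2p^{2/3} \leqs m$. A subset $R$ of size $q$ is the union of two intersecting subsets of size $p$, so $\fpr(U_R) \geqs \delta-3\varepsilon$ by Lemma \ref{l:atoms}(ii). As $q$ divides $|U_R|$, the bound \eqref{e:ext} gives
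\[
3\varepsilon \geqs K(p^{-c_0}-q^{-c_0}) \geqs Kc_0\,p^{2/3}(2p)^{-1-c_0} \geqs \frac{Kc_0}{4}\,p^{-2/5}.
\]
This is false when $K$ is large enough.
\end{proof}

\begin{lem}\label{l:inv}
Suppose $x \in H \leqs G$ and $\phi: H \to A_m$ is a surjection with $\phi(x) \ne 1$. Then
\[
\mu(F \triangle Fh)<2\kappa\delta \quad \mbox{for all } h \in H.
\]
\end{lem}

\begin{proof}
Define $H_S$ and $U_S$ using $\phi$, and write $F_S = \Fix(U_S)$. Let $S$ be the support of a $p$-cycle of $\phi(x)$, let $Y = H_S\la x \ra$, and let $L$ be the subnormal closure of $\la x \ra$ in $Y$. The action on $S$ gives a surjection $\phi_1: Y \to A_p$ with $\phi_1(x) \ne 1$.

We first show that $L$ fixes most of $F$. By Lemma \ref{l:frattini}, $x$ lies in a subgroup $Y_0 \leqs Y$ that $\phi_1$ maps onto $A_p$ with solvable kernel. Let $D$ be the subnormal closure of $\la x \ra$ in $Y_0$. Then $\phi_1(D)=A_p$, and Proposition \ref{p:descent} with $m_0=p$ gives $\fpr(D) \geqs \delta-O(p^{-2/5})$. Since $L \cap Y_0$ is subnormal in $Y_0$, we have $D \leqs L$, and hence $L = \la D^L \ra$.

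Suppose $D \leqs H' \leqs L$ and $\phi_2: H' \to A_{m'}$ is a surjection with $\phi_2(D) \ne 1$. Then $\phi_2(x) \ne 1$, because $D = \la x^D \ra$. Also $\phi_1(H')=A_p$, so $m'<p+2p^{2/3}$ by Lemma \ref{l:two}. We may therefore apply Proposition \ref{p:descent} to $D \leqs L$ with $m_0 = p+2p^{2/3}$, obtaining
\[
\fpr(L) \geqs \delta-\eta, \quad \mbox{where } \eta = O(p^{-1/3}).
\]
By Lemma \ref{l:atoms}(iii) we have $\Fix(L) \subseteq F \cap F_S$, while $\mu(F_S) \leqs \delta$ by \eqref{e:ext}. Hence
\begin{equation}\label{e:close}
\mu(F_S) \geqs \delta-\eta, \qquad \mu(F \triangle F_S) \leqs 2\eta.
\end{equation}

Next we compare the sets $F_{S'}$ as $S'$ runs over the subsets of size $p$. They all have the same measure, by Lemma \ref{l:atoms}(i). Let $R$ be a subset of size $(p-1)/2$. By Bertrand's postulate there is a prime $q$ with $p/4 \leqs q \leqs |R|$, so \eqref{e:ext} gives
\[
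\mu(F_R) \leqs \delta+(4^{c_0}-1)Kp^{-c_0} \leqs \delta+2c_0\delta.
\]
If $R \subset S'$, then $F_{S'} \subseteq F_R$ and thus $\mu(F_R \triangle F_{S'}) \leqs 2c_0\delta+\eta$. Given $h \in H$, choose subsets $R \subset S$ and $R' \subset S\phi(h)$ of size $(p-1)/2$, and a subset $S'$ of size $p$ containing both. Passing along the chain $S,R,S',R',S\phi(h)$, we get
\[
\mu(F_S \triangle F_Sh) \leqs 4(2c_0\delta+\eta).
\]
Together with \eqref{e:close}, this gives $\mu(F \triangle Fh) \leqs 8c_0\delta+8\eta$. Finally, $8c_0 \leqs \kappa$ and $p^{-1/3} \leqs p^{-c_0}<\delta/K$, so the result follows when $K$ is large enough.
\end{proof}

We can now deal with almost simple groups.

\begin{prop}\label{p:main}
Let $G$ be an almost simple group whose socle $T$ is not an alternating group. Suppose $G$ acts on $\Omega$, with $T$ transitive and $|\Omega|>1$. Then every $x \in G$ of prime order $p$ satisfies
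\[
\fpr(x) \leqs \min\{1-\lambda/8,\ Kp^{-c_0}\}.
\]
\end{prop}

\begin{proof}
Let $\chi$ be a nontrivial irreducible constituent of the permutation character. Since $T$ is transitive, $\chi$ is faithful and its restriction to $T$ has no trivial constituent. Choose $t \in T$ with $[x,t] \ne 1$. In a unitary representation affording $\chi$, with the norm used in Lemma \ref{l:rank}, Theorem B gives $2\lambda \leqs \|[x,t]-1\|_2^2 \leqs 4\|x-1\|_2^2$. In other words,
\begin{equation}\label{e:gap}
\re\chi(x) \leqs (1-\lambda/4)\chi(1).
\end{equation}
Summing over the constituents yields $\fpr(x) \leqs 1-\lambda/8$.

Suppose the second bound fails for some element. Then we may take $x$ to be extremal, and we may assume that $G = T\la x \ra = \la x^G \ra$. Define $F$ and $\delta$ as before. Let $x_1,\ldots,x_k$ be independent uniformly random conjugates of $x$, and put $F_i = \Fix(x_i)$ and $D = \la x_1,\ldots,x_k \ra$. We claim that with positive probability both of the following hold:
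\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[{\rm (a)}] for each $i$ there exists $j$ with $\mu(F_i \triangle F_ix_j) \geqs 2\kappa\delta$;
\item[{\rm (b)}] $\fpr(D) \geqs \delta^k-4kp^{-1/2}$.
\end{itemize}

Consider (a). The function $u = 1_F-\delta$ in $L^2(\Omega,\mu)$ is orthogonal to the constants and $\|u\|^2 = \delta(1-\delta)$. The average of the conjugates $y$ of $x$ acts on a constituent with character $\chi$ as the scalar $\chi(x)/\chi(1)$. So by \eqref{e:gap},
\[
\EE_y\,\mu(F \triangle Fy) = \EE_y\|u-uy\|^2 \geqs \frac{\lambda}{2}\,\delta(1-\delta) \geqs 4\kappa\delta.
\]
Since $\mu(F \triangle Fy) \leqs 2\delta$ for all $y$, it follows that $\mu(F \triangle Fy) \geqs 2\kappa\delta$ with probability at least $\kappa$. The same is true for every conjugate of $x$ in place of $x$, so (a) fails with probability at most $k(1-\kappa)^{k-1}<1/2$.

For (b), note that $G$ has no normal Sylow $p$-subgroup. By Theorem \ref{t:quoted}(iv), each nontrivial constituent of $L^2(\Omega,\mu)$ has dimension at least $(p-1)/2 \geqs p/4$. Schur's orthogonality relations then give $\EE_{g \in G}|\la ug,w \ra|^2 \leqs 4\|u\|^2\|w\|^2/p$ for all $w$. Hence
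\[
\EE_{g \in G}\,|\mu(E \cap Fg)-\delta\mu(E)| \leqs 2p^{-1/2}
\]
for every $E \subseteq \Omega$. Taking $E = F_1 \cap \cdots \cap F_{i-1}$ for each $i$ in turn, we get $\EE|\fpr(D)-\delta^k| \leqs 2kp^{-1/2}$. So (b) holds with probability at least $1/2$, and the claim follows.

Fix $x_1,\ldots,x_k$ satisfying (a) and (b). Since $\delta^k>K^kp^{-kc_0} \geqs K^kp^{-2/5}$, we have
\[
\fpr(D) \geqs (K^k-4k)p^{-2/5}.
\]
On the other hand, $G = \la D^G \ra$ has no fixed points. As $K$ is large, the conclusion of Proposition \ref{p:descent} with $m_0=p$ fails. Therefore there is a surjection $\phi: H \to A_m$ with $D \leqs H \leqs G$ and $\phi(x_i) \ne 1$ for some $i$. But $x_i$ is extremal, so Lemma \ref{l:inv} contradicts (a).
\end{proof}

\begin{prop}\label{p:alt}
Let $G$ be an almost simple group with socle $T=A_m$. Suppose $G$ acts on $\Omega$, with $T$ transitive and $|\Omega|>1$. If $m \geqs 9$, assume that no subgroup $\Alt(B)$ with $|B|>m/2$ has a fixed point. Then every $x \in G$ of prime order $p$ satisfies
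\[
\fpr(x) \leqs \min\{1-\lambda',\ O(p^{-2/5})\},
\]
where $\lambda'>0$ is an absolute constant.
\end{prop}

\begin{proof}
We may assume $m \geqs 9$, so that $G \leqs S_m$. Fix a point $\omega$. The maximal sets $B$ with $|B| \geqs 3$ and $\Alt(B) \leqs G_\omega$ are pairwise disjoint and have size at most $m/2$. A random subset of size $j \geqs 3$ lies in one of them with probability at most $2^{1-j}$. Thus
\[
\fpr(\Alt(S)) \leqs 2^{1-|S|} \quad \mbox{whenever } |S| \geqs 3.
\]
The commutator of $x$ with a suitable $3$-cycle is a nontrivial element of a natural subgroup $A_6$. So a $3$-cycle is a product of $O(1)$ conjugates of $x^{\pm 1}$. It moves at least $3/4$ of $\Omega$, which gives the first bound.

For the second, we may assume $p \geqs 5$. Let $S$ be the support of a $p$-cycle of $x$, and put $L = \Alt(S)\la x \ra$. Then $L = \la x^L \ra$, and Proposition \ref{p:descent} with $m_0=p$ gives $\fpr(x) \leqs 2^{1-p}+O(p^{-2/5})$.
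\end{proof}

\begin{proof}[Proof of Theorem A]
Let $G$ be primitive on $\Omega$ and assume it is not a Cameron group. It suffices to prove that
\begin{equation}\label{e:two}
\fpr(x) \leqs 1-\lambda_1 \quad \mbox{and} \quad \fpr(x) = O(p^{-c_0}),
\end{equation}
where $\lambda_1>0$ is absolute and the constant $K$ is now fixed. Indeed, for a suitable $c>0$ the first bound gives the theorem for small $p$ and the second gives it for large $p$.

We may assume that $x$ fixes a point $\omega$. Let $N$ be a minimal normal subgroup of $G$. Then $N$ is transitive, so $x$ does not centralize it. If $N$ is abelian, then $\fpr(x) = 1/|N:\bC_N(x)|$. This is at most $1/p$, since either $N$ is a $p$-group or $x$ acts nontrivially on $N/\bC_N(x)$.

So let $N = T_1 \times \cdots \times T_r$, where the $T_i$ are nonabelian simple groups, permuted transitively by $G_\omega$. As $G_\omega$ is maximal, $N_\omega$ is a maximal $G_\omega$-invariant proper subgroup of $N$. There are two cases.

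\medskip
\noindent\emph{Case 1. The element $x$ normalizes every $T_i$.}

We may assume that $x$ acts nontrivially on $T=T_1$. Let $\Delta$ be a $T$-orbit containing a fixed point of $x$, and note that $|\Delta|>1$. Set $Y = T\la x \ra$ and $Z = \bC_Y(T)$, so that $|Z| \leqs p$ and $Y/Z$ is almost simple. A perfect subgroup of $T$ that preserves a $Z$-orbit must fix it pointwise, because $Z$ is abelian. In particular, $Z$ has more than one orbit on $\Delta$.

Apply Proposition \ref{p:main} or \ref{p:alt} to the action of $Y/Z$ on these orbits. This gives the bounds \eqref{e:two} on every such $\Delta$, and hence on $\Omega$, unless $T=A_m$ with $m \geqs 9$ and some $\Alt(B)$ with $|B|>m/2$ fixes a point.

In the latter situation we may suppose that $\Alt(B) \leqs G_\omega$, with $B$ maximal. Then $B$ is the unique such set and $|B|<m$, so it is preserved by the normalizer of $T_1$ in $G_\omega$. Let $R_1$ be the stabilizer of $B$ in $T_1$, and let $R_i \leqs T_i$ be its $G_\omega$-conjugates. The group $R = R_1 \times \cdots \times R_r$ is $G_\omega$-invariant and contains $N_\omega$, so $N_\omega=R$. Since $R$ is self-normalizing in $N$, we have $\bC_G(N)=1$. Hence $G \leqs S_m \wr S_r$, acting on $r$-tuples of subsets of size $m-|B|$. This contradicts our assumption that $G$ is not a Cameron group.

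\medskip
\noindent\emph{Case 2. The element $x$ permutes $T_1,\ldots,T_p$ cyclically, after renumbering.}

For suitable $t \in T_1$ and $t' \in T_1$, the commutator $[[x,t],t']$ is a nontrivial element of $T_1$. It moves at most four times as many points as $x$, so the first bound in \eqref{e:two} follows from Case 1. For the second we may assume $p \geqs 3$.

Let $R_i$ be the projection of $N_\omega$ to $T_i$. If $R_1<T_1$, then $N_\omega = R_1 \times \cdots \times R_r$ by maximality, and $\Omega$ is the product of the coset spaces $T_i/R_i$. Each has size at least $5$. The first coordinate of a fixed point of $x$ determines the next $p-1$, so $\fpr(x) \leqs 5^{1-p}$.

Finally, suppose $R_1=T_1$. By Theorem \ref{t:quoted}(v), $N_\omega$ is a product of full diagonal subgroups. The corresponding partition is $G_\omega$-invariant and its parts have size at least $2$. Since $p$ is prime, no part lies in $\{1,\ldots,p-1\}$, and thus $N_\omega \cap T_1\cdots T_{p-1} = 1$. Put $V = T_1\cdots T_{p-2}$. If $v \in V$ and $x$ fixes $\omega v$, then $v^xv^{-1}$ lies in this intersection, which forces $v=1$. This holds for each fixed point $\omega$ of $x$. So every $V$-orbit that meets $\Fix(x)$ is regular and meets it exactly once, whence $\fpr(x) \leqs 60^{2-p}$.
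\end{proof}

The exponent in Theorem A is small mainly because of the number $k$ of conjugates used in Proposition \ref{p:main}, whereas \cite{BG} shows that the true order of magnitude is $1/p$. Can the bound $\fpr(x) \leqs p^{-1+o(1)}$ be proved without the classification?

\end{document}
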